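\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{{\cal M}}
\newcommand{\N}{{\cal N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title{\bf On internal solitary waves, bores, and gravity currents of large amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all supercritical speeds at which two layers of ideal fluid in a channel carry a solitary wave of depression. If the lower layer is deeper than the critical depth, there is such a wave at every supercritical speed below that of the bore. Its interface is an analytic graph, and it broadens into a bore at the end of the range. As consequences, we obtain bores of depression for all depths, and steady gravity currents, including that of Benjamin. The waves are mountain pass solutions of a two-phase free boundary problem, found by minimizing on a set of Nehari type.
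\end{abstract}

\section{Introduction}

Steady waves on the interface between two fluids have a large analytical and numerical literature (see, e.g., \cite{AT1,AT2,Be,CWW1,CWW2,DV,Mi,TV}). Our aim here is to prove the existence of solitary waves of depression throughout their expected range of speeds, and of the fronts that arise as their limits.

Let the channel $S=\R\times(0,1)$ contain an ideal fluid of density $a$ beneath one of density $b<a$. In a frame moving with the wave, both layers flow irrotationally and have speed $c$ far upstream, where the lower layer has depth $h$. We write the velocity as $c\rho^{-1/2}(\psi_y,-\psi_x)$, where $\rho$ is the density, and put $\lambda=g(a-b)/c^2$, where $g$ is gravity. The Euler equations become
\begin{equation}\label{1.1}
\left\{\begin{aligned}
\Delta\psi&=0&&\text{in }S\setminus F\\[4pt]
\psi=0,\quad |\nabla\psi^-|^2-|\nabla\psi^+|^2&=a-b+2\lambda(h-y)&&\text{on }F\\[4pt]
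\psi(x,0)=-\sqrt a\,h,\quad \psi(x,1)&=\sqrt b\,(1-h)&&\text{for }x\in\R.
\end{aligned}\right.
\end{equation}
Here $F=S\cap\partial\set{\psi<0}$ is the interface, and $\nabla\psi^-$, $\nabla\psi^+$ are the limits of $\nabla\psi$ from the lower and upper fluid. We treat $\lambda$ as an independent parameter and also allow $a=b$, which is the Boussinesq model. Let
\begin{equation}\label{1.2}
\lambda_0=\frac ah+\frac b{1-h},\qquad
\lambda_*=\big(\sqrt a+\sqrt b\big)^2,\qquad
h_*=\frac{\sqrt a}{\sqrt a+\sqrt b}.
\end{equation}
The value $\lambda_0$ corresponds to the speed of infinitesimal long waves, and the flow is supercritical when $\lambda<\lambda_0$. The value $\lambda_*$ corresponds to the speed of a bore, that is, a front joining the depths $h$ and $h_*$.

Computations indicate that for $h>h_*$ there is a solitary wave of depression for every $\lambda\in(\lambda_*,\lambda_0)$, and that it broadens into a bore as $\lambda\searrow\lambda_*$. We prove both statements for all densities and all $h>h_*$ (see Theorems \ref{T2} and \ref{T3}). Letting $h\nearrow1$, we then obtain steady gravity currents (see Theorem \ref{T4}).

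A solitary wave is a saddle point of a nondifferentiable functional $J$, so neither smooth critical point theory nor the theory of minimizing free boundaries applies to it directly. We use the main idea of Perera \cite{Pe}, which goes back to Jerison and Perera \cite{JP}. One looks for a Nehari set $\M$ such that each of its points is the highest point of an explicit, nonradial, mountain pass path. The mountain pass level then equals $\inf_\M J$, and comparison arguments become available for a solution that does not minimize $J$.

The paths in \cite{Pe} multiply one phase by a constant and depend on a superlinear source term, which \eqref{1.1} lacks. Ours remove or insert a vertical slab at the trough. Such paths were used for ordinary differential equations by Jeanjean and Tanaka \cite{JT}, and the associated constrained problem is of the kind studied by Alessio and Montecchiari \cite{AM}. The comparison we make is a vertical rearrangement. The ordinary one may increase $J$, since it moves the gravitational term in the wrong direction. We instead rearrange $\psi/(h-y)$ as a radial function in $\R^3$, with radius $h-y$. This does not increase $J$ when $a\ge b$, and it is the reason why our waves do not overturn. Lifting a stream function to a higher dimension in this way is a device from the theory of vortex rings and pairs (see Ni \cite{Ni} and Burton \cite{Bu}).

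The closest earlier work is that of Amick and Turner \cite{AT1}. They found an unbounded connected set of solitary waves, and showed that along it either a bore appears or the streamlines develop vertical tangents. This alternative leaves open whether broadening occurs and which speeds are attained. Broadening was computed by Turner and Vanden-Broeck \cite{TV}, and small waves and bores, with $h$ near $h_*$, were constructed in \cite{AT2,Mi}. Chen, Walsh, and Wheeler \cite{CWW1} continued the small bores globally. In \cite{CWW2} they proved that the bores of elevation overturn, and that the bores of depression either overturn or converge to a gravity current. Thus their construction of gravity currents is conditional. We know of no earlier proof of existence for the whole range of speeds or depths. Kriventsov and Weiss \cite{KW} have applied min-max methods to surface waves on a single fluid.

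We do not prove that our waves are unique or that they lie on the branches of \cite{AT1,CWW1}. We also do not treat solitary waves of elevation with $a>b$, for which overturning is expected.

\section{Statement of results}

Let $a\ge b>0$, $\lambda>0$, and $0<h<1$. All our interfaces lie in $\set{y\le h}$, so we may replace the right-hand side of the free boundary condition in \eqref{1.1} by
\[
Q(y)=a-b+2\lambda(h-y)_+\ge0.
\]
For $0<\eta<1$, let $\Psi_\eta(y)$ be the function that is affine on $[0,\eta]$ and on $[\eta,1]$ and takes the values $-\sqrt a\,h$, $0$, $\sqrt b\,(1-h)$ at $0$, $\eta$, $1$. The undisturbed flow is $\Psi_h$.

Let $E=L^2(0,1)$, with norm $\norm{\cdot}$. For $\phi\in H^1_0(0,1)$ and $\psi=\Psi_h+\phi$, put
\[
V(\phi)=\int_0^1\Big[(\psi')^2+Q\chi_{\set{\psi<0}}\Big]dy-\int_0^1\Big[(\Psi_h')^2+Q\chi_{(0,h)}\Big]dy,
\]
and put $V=\infty$ on the rest of $E$. We regard a function $u$ on $S$ as a curve $x\mapsto u(x)=u(x,\cdot)$ in $E$, and define
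\[
L_u(x)=\norm{u'(x)}^2+V(u(x)),\qquad J(u)=\int_\R L_u\,dx
\]
for $u\in H^1(\R;E)$, with $J=\infty$ on the rest of $L^2(S)$. Lemma \ref{L2} shows that $J$ is well defined when $\lambda<\lambda_0$. We use a notion of weak solution modeled on that of Weiss \cite{We}.

\begin{definition}\label{D1}
Let $\psi$ be of class $H^1$ on bounded subsets of $S$ and have the boundary values in \eqref{1.1}, and let $\chi=\chi_{\set{\psi<0}}$. We call $\psi$ a variational solution if $-\Delta\psi\ge0$ in $S$ and
\begin{gather}
\label{2.1}\int_S\nabla\psi\cdot\nabla(\xi\psi)=0,\\
\label{2.2}\int_S\Big[\big(|\nabla\psi|^2+Q\chi\big)\divg\Xi-2\,\nabla\psi\cdot(D\Xi)\nabla\psi+\chi\,\nabla Q\cdot\Xi\Big]=0
\end{gather}
for all $\xi\in C_0^\infty(S)$ and $\Xi\in C_0^\infty(S,\R^2)$.
\end{definition}

\begin{definition}\label{D2}
A profile $\phi\in E$ is admissible if $\phi\ge0$ and $\phi(y)/(h-y)$ is nondecreasing on $(0,h)$. A function $u$ on $S$ is monotone if its profiles $u(x)$ are admissible and $u$ is either even in $x$ and nonincreasing in $|x|$, or nonincreasing in $x$.
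\end{definition}

Suppose that $\psi=\Psi_h+u$ is continuous on $\overline S$ and has the boundary values in \eqref{1.1}, and that $u$ is monotone. Let $\eta(x)\in(0,h]$ be the smallest zero of $\psi(x,\cdot)$. Since $\psi/(h-y)=u/(h-y)-\sqrt a$ for $y<h$, we have $\set{\psi<0}=\set{y<\eta(x)}$. In the following regularity theorem, proved in Section \ref{Regularity}, we also allow $h=1$, with $\Psi_1=\sqrt a\,(y-1)$.

\begin{theorem}\label{T1}
Let $0<h\le1$, and let $\psi=\Psi_h+u\in C(\overline S)$ be a variational solution with $u$ monotone and $\eta\not\equiv h$. Then $\eta$ is continuous on $\R$ and real analytic on $\set{\eta<1}$, the function $\psi$ is smooth up to $F$ from either side, and \eqref{1.1} holds classically. If $h<1$, then $\eta<h$ everywhere and $\psi>0$ above $F$.
\end{theorem}

To produce solutions to which this theorem applies, assume that
\begin{equation}\label{2.3}
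h_*<h<1,\qquad \lambda_*<\lambda<\lambda_0.
\end{equation}
Let $\Gamma$ be the class of paths $\gamma\in C([0,1],L^2(S))$ with $\gamma(0)=0$ and $J(\gamma(1))<0$, and let
\[
m=\inf_{\gamma\in\Gamma}\,\sup_{t\in[0,1]}J(\gamma(t)).
\]
Put $\N=\set{\phi\in E\setminus\set0:V(\phi)\le0}$. Our Nehari set is
\begin{multline*}
\M=\big\{u\in H^1(\R;E):u\text{ is even and monotone},\\
u(0)\in\N,\ u(x)\notin\N\text{ for }x\ne0\big\}.
\end{multline*}
The next two propositions are proved in Sections \ref{Rearrangement} and \ref{Nehari}.

\begin{proposition}\label{P1}
Assume \eqref{2.3}. There is a continuous map $R:L^2(S)\to L^2(S)$ with $R0=0$ such that $Ru$ is even and monotone and $J(Ru)\le J(u)$ for all $u$.
\end{proposition}

\begin{proposition}\label{P2}
Assume \eqref{2.3}. Then $J$ attains its infimum on $\M$, and
\[
0<m=\min_\M J\le C_0,
\]
where $C_0$ depends only on $a$ and $b$. For every minimizer $u$, the function $\Psi_h+u$ is a variational solution.
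\end{proposition}

By a classical solution with interface $\eta$ we mean a solution $\psi\in C(\overline S)$ of \eqref{1.1} for which $F$ is the graph of $\eta\in C^2(\R,(0,1))$, and $\psi$ is negative below $F$, positive above $F$, and $C^2$ up to the boundary of each layer.

\begin{definition}\label{D3}
A solitary wave of depression is a classical solution that is even in $x$, satisfies $\eta<h$ and $\eta(\pm\infty)=h$, and has finite energy:
\[
\int_{\set{\psi<0}}\big|\nabla\psi-(0,\sqrt a)\big|^2+\int_{\set{\psi>0}}\big|\nabla\psi-(0,\sqrt b)\big|^2+\int_\R(h-\eta)^2dx<\infty.
\]
\end{definition}

The principal result of the paper, proved in Section \ref{Solitary}, reads as follows.

\begin{theorem}\label{T2}
Let $a\ge b>0$, $0<h<1$, and $0<\lambda<\lambda_0$. Problem \eqref{1.1} has a solitary wave of depression if and only if $h>h_*$ and $\lambda>\lambda_*$. In that case $\Psi_h+u$ is such a wave for every minimizer $u$ of $J$ on $\M$, and its interface $\eta$ is real analytic on $\R$ and strictly increasing on $[0,\infty)$.
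\end{theorem}

A bore is a classical solution with $\eta(\infty)=h$ and $\eta(-\infty)=h_*\ne h$ such that $\psi(x,\cdot)$ tends uniformly to $\Psi_h$ as $x\to\infty$ and to $\Psi_{h_*}$ as $x\to-\infty$.

\begin{theorem}\label{T3}
Let $a\ge b>0$, $h_*<h<1$, and $\lambda_j\searrow\lambda_*$, and let $\eta_j$ be the interfaces of waves given by minimizers in Theorem \ref{T2}. Then $\eta_j(0)\to h_*$, and the half-widths $T_j>0$ defined by $\eta_j(T_j)=(h+h_*)/2$ tend to infinity. A subsequence of $\eta_j(T_j+\cdot)$ converges locally uniformly to the interface of a bore with $\lambda=\lambda_*$. This interface is real analytic and strictly increasing.
\end{theorem}

This theorem also gives bores of elevation when $1/2\le h<h_*$. Indeed, for $\lambda=\lambda_*$, problem \eqref{1.1} is unchanged if $(a,b,h)$ is replaced by $(\lambda_*h^2,\lambda_*(1-h)^2,h_*)$, and this substitution exchanges $h$ and $h_*$. Hence a bore exists for every $h\in[1/2,1)\setminus\set{h_*}$. When $a=b$, reflection in $y=1/2$ turns Theorems \ref{T2} and \ref{T3} into the corresponding results for waves of elevation with $h<1/2$.

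In our last result the upper fluid is stagnant and the interface meets the lid.

\begin{theorem}\label{T4}
Let $a\ge b>0$, $h=1$, and $\lambda=\lambda_*$. There are $\eta\in C(\R)$ and $\psi\in C(\overline S)$ with the following properties.
\begin{enumerate}
\item[$(i)$] $\eta=1$ on $[0,\infty)$, $\eta$ is real analytic and strictly increasing on $(-\infty,0)$, and $\eta(-\infty)=h_*$.
\item[$(ii)$] $\psi<0$ below the graph of $\eta$, $\psi=0$ above it, \eqref{1.1} holds classically, and $\nabla\psi$ is bounded near the contact point $(0,1)$.
\item[$(iii)$] $\psi(x,\cdot)$ tends uniformly to $\Psi_1$ as $x\to\infty$ and to $\Psi_{h_*}$ as $x\to-\infty$.
\end{enumerate}
\end{theorem}

Here $b$ only fixes the Bernoulli constant, and $h_*$ takes every value in $[1/2,1)$. For $a=b$ the stream stagnates at the contact point and leaves at half the depth of the channel. This is the energy-conserving gravity current proposed by Benjamin \cite{Be}. We refer to \cite{CWW2} for the study of the contact angle. Theorems \ref{T3} and \ref{T4} are proved in Section \ref{Limits}.

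\begin{notation}
We write $\phi_\eta=\Psi_\eta-\Psi_h$ and
\[
p(\eta)=\frac a\eta+\frac b{1-\eta},\qquad P(\eta)=(h-\eta)^2p(\eta)-\lambda(h-\eta)_+^2.
\]
The function $p$ is strictly convex, $p(h)=\lambda_0$, and $\min p=p(h_*)=\lambda_*$. So under \eqref{2.3}, $P$ has exactly two zeros in $(0,h)$, and both are simple. The letters $C$ and $\kappa$ denote positive constants that may change from line to line.
\end{notation}

\section{Rearrangement}\label{Rearrangement}

This section contains the proof of Proposition \ref{P1}. We begin with two lemmas on $V$.

\begin{lemma}\label{L1}
Let $\phi\in H^1_0(0,1)$, let $\eta$ be the smallest zero of $\psi=\Psi_h+\phi$, and let $d=\norm{(\phi-\phi_\eta)'}$. Then
\begin{equation}\label{3.1}
V(\phi)\ge P(\eta)+d^2.
\end{equation}
Equality holds if $\psi\ge0$ on $(\eta,1)$, in particular if $\phi$ is admissible.
\end{lemma}

\begin{proof}
Since $\psi-\Psi_\eta$ vanishes at $0$, $\eta$, and $1$,
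\begin{align*}
\norm{\psi'}^2&=d^2+\frac{ah^2}{\eta}+\frac{b(1-h)^2}{1-\eta}\\
&=d^2+\norm{\Psi_h'}^2+(a-b)(h-\eta)+(h-\eta)^2p(\eta).
\end{align*}
Moreover $Q\ge0$, $\set{\psi<0}\supset(0,\eta)$, and $\int_\eta^hQ\,dy=(a-b)(h-\eta)+\lambda(h-\eta)_+^2$.
\end{proof}

\begin{lemma}\label{L2}
Let $\lambda<\lambda_0$. Then $V$ is lower semicontinuous on $E$ and has compact sublevel sets, and there is an $r_0>0$ such that
\begin{equation}\label{3.2}
V(\phi)\ge\kappa\norm\phi^2\quad\text{whenever }\norm\phi\le r_0.
\end{equation}
In particular, $\N$ is a compact subset of $\set{\norm\phi>r_0}$. The functional $J:L^2(S)\to(-\infty,\infty]$ is lower semicontinuous.
\end{lemma}

\begin{proof}
We have $V(\phi)\ge\frac12\norm{\phi'}^2-C$, and $\int Q\chi_{\set{\psi<0}}$ is lower semicontinuous under uniform convergence. This gives the first two claims.

Since $p(h)>\lambda$, there is a $\delta>0$ such that $P(\eta)\ge\kappa(h-\eta)^2$ and $\norm{\phi_\eta}\le C|h-\eta|$ for $|h-\eta|\le\delta$. If the smallest zero $\eta$ of $\Psi_h+\phi$ is in this range, then \eqref{3.2} follows from \eqref{3.1} and $\norm{\phi-\phi_\eta}\le d$. Otherwise $b\delta^2\le\phi(\eta)^2\le\norm\phi\norm{\phi'}$. For small $r_0$ this forces $\norm{\phi'}$ to be so large that $V(\phi)\ge1$.

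It follows that $V(\phi)+C\norm\phi^2\ge0$ on $E$, and the last claim is a consequence of Fatou's lemma.
\end{proof}

For $0\le\phi\in H^1_0(0,1)$, expanding the square in the definition of $V$ gives
\begin{equation}\label{3.3}
V(\phi)=\norm{\phi'}^2+2\big(\sqrt a-\sqrt b\big)\phi(h)-\int_0^hQ\,\chi_{\set{\phi\ge\sqrt a\,(h-y)}}\,dy.
\end{equation}
Given $0\le\phi\in E$, regard $v(s)=\phi(h-s)/s$ as a radial function on the ball of radius $h$ in $\R^3$, and let $v^*$ be its Schwarz symmetrization. Define
\[
\phi^\sharp(y)=\begin{cases}(h-y)\,v^*(h-y)&\text{if }y<h\\[3pt]\phi(y)&\text{if }y\ge h.\end{cases}
\]

\begin{lemma}\label{L3}
The profile $\phi^\sharp$ is admissible, the map $\phi\mapsto\phi^\sharp$ is nonexpansive in $E$, and $V(\phi^\sharp)\le V(\phi)$.
\end{lemma}

\begin{proof}
Admissibility is clear. The map is nonexpansive because $\int_0^h\phi^2dy=\int_0^hv^2s^2ds$ and Schwarz symmetrization is nonexpansive in $L^2$.

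Let $0\le\phi\in H^1_0(0,1)$, and suppose first that $\phi$ is Lipschitz and $\phi(h)>0$. Then $v(s)\to\infty$ as $s\to0$, and $v'<0$ near $0$. So there is a $\delta>0$ such that $v$ decreases on $(0,\delta]$ and $v\le v(\delta)$ on $[\delta,h]$. Hence $v^*=v$ on $(0,\delta]$, and $\phi^\sharp=\phi$ on $[h-\delta,1]$. Since $((sv)')^2=s^2(v')^2+(sv^2)'$ and $v(h)=0$,
\[
\int_0^{h-\delta}(\phi')^2dy=\int_\delta^h(v')^2s^2ds-\delta\,v(\delta)^2,
\]
and likewise for $\phi^\sharp$ and $v^*$. The P\'olya--Szeg\H{o} inequality for $\min(v,v(\delta))$ therefore gives
\[
\phi^\sharp\in H^1_0(0,1),\qquad \big\|(\phi^\sharp)'\big\|\le\norm{\phi'},\qquad\phi^\sharp(h)=\phi(h).
\]
By density, nonexpansiveness, and weak compactness, these three statements hold for all nonnegative $\phi\in H^1_0(0,1)$.

The last integral in \eqref{3.3} equals
\[
\int_0^h\left(\frac{a-b}{s^2}+\frac{2\lambda}s\right)\chi_{\set{v\ge\sqrt a}}\,s^2ds.
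\]
The weight in parentheses is decreasing because $a\ge b$. So this integral does not decrease when $v$ is replaced by $v^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
We obtain $Ru$ by taking the positive part of $u$, applying $\sharp$ to each profile, and then performing Steiner symmetrization in $x$. Each step is nonexpansive in $L^2(S)$ and fixes $0$. Steiner symmetrization preserves order and commutes with multiplication by positive constants, so it keeps the profiles admissible. It remains to show that no step increases $J$, and we may assume that $J(u)<\infty$.

We have $V(\phi)=V(\max(\phi,0))+V(\min(\phi,0))$. The last term is nonnegative by \eqref{3.1}, since the corresponding zero satisfies $\eta\ge h$. This and Lemma \ref{L3} show that the first two steps do not increase $V(u(x))$. Being nonexpansive in $E$, they do not increase $\norm{u'(x)}$ either.

For the third step, let $u\ge0$. If $u$ has bounded support, we may integrate the terms of \eqref{3.3} separately in $x$. Steiner symmetrization does not increase $\int_S|\nabla u|^2$ and preserves the other two integrals, so it does not increase $J$.

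In general, choose $x_j\to\infty$ with $V(u(\pm x_j))\to0$. The profiles $u(\pm x_j)$ are bounded in $H^1_0(0,1)$ and tend to $0$ in $E$, hence uniformly. By \eqref{3.3},
\[
\big|V(\phi)-\norm{\phi'}^2\big|\le C\max\phi\quad\text{for }\phi\ge0,
\]
so they tend to $0$ in $H^1_0(0,1)$. Let $u_j$ equal $u$ for $|x|\le x_j$, vanish for $|x|\ge x_j+1$, and be affine in $x$ in between. Then $u_j\to u$ in $L^2(S)$, and $J(u_j)\to J(u)$ by the same estimate. The lower semicontinuity of $J$ finishes the proof.
\end{proof}

\section{Nehari set}\label{Nehari}

Here we prove Proposition \ref{P2}, assuming \eqref{2.3} throughout. The first step is to show that, away from the origin, $V$ can be decreased at a definite rate near the level zero.

\begin{lemma}\label{L4}
There are $\eps_0,\theta,\tau>0$ with the following property. If $\phi$ is admissible, $\norm\phi\ge r_0$, and $V(\phi)\le\eps_0$, then there is a $1$-Lipschitz curve $\Phi:[0,\tau]\to E$ with $\Phi(0)=\phi$ and
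\[
V(\Phi(t))\le V(\phi)_+-\theta t.
\]
\end{lemma}

\begin{proof}
Write $V(\phi)=P(\eta)+d^2$ as in Lemma \ref{L1}. Let $\delta>0$ be small and take $\eps_0\le\delta^2$ and $\theta,\tau\le\delta$. If $V(\phi)\le-\delta^2$, the constant curve will do. If $d\ge\delta$, take $\Phi(t)=\phi+(t/d)(\phi_\eta-\phi)$. The sign of $\Psi_h+\Phi(t)$ changes only at $\eta$, so
\[
V(\Phi(t))=P(\eta)+(d-t)^2\le V(\phi)-\delta t.
\]

In the remaining case, $|P(\eta)|\le2\delta^2$ and $\norm{\phi_\eta}\ge r_0-\delta$. For small $\delta$, this places $\eta$ near one of the two simple zeros of $P$ in $(0,h)$. For $\sigma$ near $\eta$, compose $\Psi_h+\phi$ with the piecewise affine map taking $0,\sigma,1$ to $0,\eta,1$, and write the result as $\Psi_h+\phi^\sigma$. The map $\sigma\mapsto\phi^\sigma$ is Lipschitz in $E$ with a uniform constant, since $\norm{\phi'}$ is bounded. Let $d_1^2$ and $d_2^2$ be the contributions of $(0,\eta)$ and $(\eta,1)$ to $d^2$. By Lemma \ref{L1},
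\[
V(\phi^\sigma)=P(\sigma)+\frac\eta\sigma\,d_1^2+\frac{1-\eta}{1-\sigma}\,d_2^2.
\]
The derivative in $\sigma$ is $P'(\sigma)+O(\delta^2)$, which is bounded away from $0$ in a fixed neighborhood of either zero. We obtain $\Phi$ by moving $\sigma$ in the direction of decrease at a small constant speed.
\end{proof}

We may assume that $\eps_0\le\theta\tau/4$. Let $U\in H^1((x_0,\infty);E)$ satisfy $V(U(x))\ge0$ for $x>x_0$ and $\int_{x_0}^\infty L_U\,dx<\infty$, and suppose that Lemma \ref{L4} applies to $\phi=U(x_0)$. Put $\eps=V(\phi)_+$, and extend $U$ to $x<x_0$ by
\[
U(x)=\Phi(\ell(x)),\qquad \ell(x)=\min\set{\tau,\ \theta(x-x_0)^2/8}.
\]
Since $(\ell')^2\le\theta\ell/2$,
\begin{equation}\label{4.1}
L_U(x)\le\eps-\frac\theta2\,\ell(x)\quad\text{for a.e. }x<x_0.
\end{equation}
Consider the path
\begin{equation}\label{4.2}
\zeta_t(x)=U(|x|+t),\qquad J(\zeta_t)=2\int_t^\infty L_U\,dx,\qquad t\in\R.
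\end{equation}
It is continuous in $L^2(S)$ and tends to $0$ as $t\to\infty$. By \eqref{4.1}, $J(\zeta_t)\to-\infty$ as $t\to-\infty$. After reparametrization it therefore gives an element of $\Gamma$, and \eqref{4.1} yields
\begin{equation}\label{4.3}
m\le2\int_{x_0}^\infty L_U\,dx+C\,V(U(x_0))_+^{3/2}.
\end{equation}

In particular, let $u\in\M$ with $J(u)<\infty$, and take $U=u$ on $[0,\infty)$. Then $L_U<0$ on $(-\infty,0)$, $L_U\ge0$ on $(0,\infty)$, and $L_U>0$ just to the right of $0$. So $J(\zeta_t)$ has a strict maximum at $\zeta_0=u$, and
\begin{equation}\label{4.4}
m\le\inf_\M J.
\end{equation}

\begin{lemma}\label{L5}
We have $m\le C_0(a,b)$, and there is a $u\in\M$ with $J(u)\le m$.
\end{lemma}

\begin{proof}
Let $\eta_1\in(h_*,h)$ be the larger zero of $P$ in $(0,h)$, and let $\eta(x)=\min(h,\eta_1+|x|)$. Then $x\mapsto\phi_{\eta(x)}$ belongs to $\M$. For $h_*\le\eta\le h$ we have $|\partial_\eta\Psi_\eta|\le\sqrt a/h_*$ and $P(\eta)\le a/h_*+b$. So \eqref{4.4} gives the first claim.

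Take $\gamma_j\in\Gamma$ with $\sup J(\gamma_j)\le m+1/j$. By Proposition \ref{P1} we may assume that every $\gamma_j(t)$ is even and monotone. Since $V\ge-C\norm\cdot^2$, the path $\gamma_j$ is bounded in $H^1(\R;E)$. By interpolation it is continuous in the norm $\sup_x\norm{u(x)}$. Hence
\[
D(t)=\inf_{x\in\R}\,\dist\big(\gamma_j(t)(x),\N\big)
\]
is continuous. We have $D(0)>0$, and $D(1)=0$ because $J(\gamma_j(1))<0$. Choose $u_j=\gamma_j(t)$ with $0<D(t)<1/j$. Then $V(u_j(x))\ge0$ for all $x$, and $\dist(u_j(x_j),\N)<1/j$ for some $x_j\ge0$.

For large $j$ there is an $s_j>0$ with $\norm{u_j(x_j+s_j)}=r_0$. Put
\[
U_j(x)=u_j\big(x_j+(x+s_j)_+\big),\qquad x\in\R.
\]
These curves are uniformly H\"older continuous in $E$. For each $\delta>0$, all their values lie within $C\sqrt\delta$ of the compact set $\set{V\le C/\delta}$. Along a subsequence, therefore, $U_j\to U$ locally uniformly and $s_j\to s\in[0,\infty]$. The limit is nonincreasing in $x$, has admissible profiles, and satisfies $\norm{U(0)}=r_0$. By Fatou's lemma,
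\begin{equation}\label{4.5}
2\int_{-s}^\infty\Big(\norm{U'}^2+V(U)_+\Big)dx\le m.
\end{equation}
Together with \eqref{3.2}, this shows that $U\in H^1((0,\infty);E)$.

We claim that $U$ meets $\N$ at some $x\ge-s$. If $s<\infty$, then $U(-s)\in\N$. Suppose that $s=\infty$ and that $U$ avoids $\N$. Then $V(U)\ge0$ on $\R$, and $I(x)=\int_{-\infty}^xL_U$ is positive and bounded. For $x\le0$ with $V(U(x))\le\eps_0$, inequalities \eqref{4.3} and \eqref{4.5} give $I(x)\le C\,V(U(x))^{3/2}$. With a larger $C$ this also holds when $V(U(x))>\eps_0$. Thus $I\le C(I')^{3/2}$, that is, $(I^{1/3})'\ge\kappa$, almost everywhere on $(-\infty,0)$. This is impossible for a positive function, and the claim follows.

Let $x_0<0$ be the last point at which $U$ lies in $\N$. Then $u(x)=U(|x|+x_0)$ belongs to $\M$, and $J(u)\le m$ by \eqref{4.5}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
By \eqref{4.4} and Lemma \ref{L5}, $m=\min_\M J\le C_0$. This minimum is positive, because elements of $\M$ are nonconstant and satisfy $V(u(x))\ge0$ for $x\ne0$.

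Let $u$ be a minimizer, let $\zeta_t$ be the path \eqref{4.2} through $u$, and let $\psi^t=\Psi_h+\zeta_t$. The extension $U$ is of class $H^1$ on bounded subsets of $S$. By the continuity of translations, $\psi^t$ is continuous in $t$ in $H^1_{\rm loc}$, and $\chi_{\set{\psi^t<0}}$ is continuous in $L^1_{\rm loc}$. For small $\sigma\ge0$, let $A_\sigma\psi$ be one of
\[
\psi+\sigma\xi\ \ (\xi\ge0),\qquad (1+\sigma\xi)\,\psi,\qquad \psi\circ(\mathrm{id}+\sigma\Xi)^{-1}.
\]
The first deformation does not enlarge $\set{\psi<0}$, and the second leaves it unchanged. In each case, uniformly for $|t|\le1$,
\[
J(A_\sigma\psi^t-\Psi_h)\le J(\zeta_t)+\sigma\,e(t)+o(\sigma).
\]
Here $e(t)$ is, respectively, $2\int\nabla\psi^t\cdot\nabla\xi$, twice the integral in \eqref{2.1}, or the integral in \eqref{2.2}, evaluated at $\psi^t$. It is continuous in $t$.

Suppose that $e(0)<0$, and choose $0<\delta<1$ such that $e\le e(0)/2$ on $[-\delta,\delta]$. Let $\sigma(t)\ge0$ be small and continuous, supported in $[-\delta,\delta]$, and equal to a positive constant near $0$. Since $J(\zeta_t)$ has a strict maximum $m$ at $t=0$, the supremum of $J$ along $A_{\sigma(t)}\psi^t-\Psi_h$ is less than $m$. This contradicts the definition of $m$, so $e(0)\ge0$. The first deformation now gives $-\Delta\psi^0\ge0$. The other two, applied with $\pm\xi$ and $\pm\Xi$, give \eqref{2.1} and \eqref{2.2}.
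\end{proof}

\section{Regularity}\label{Regularity}

We turn to the proof of Theorem \ref{T1}. The first lemma does not use monotonicity.

\begin{lemma}\label{L6}
Let $\psi$ be a variational solution. Then $|\nabla\psi|^2\in BMO_{\rm loc}(S)$, with local bounds depending only on bounds for $a$, $\lambda$, and the local Dirichlet integrals of $\psi$. In particular, $\psi$ is continuous in $S$. It is harmonic in $S\setminus F$, and in each component of the interior of $\set{\psi\ge0}$ it is either positive or identically zero.
\end{lemma}

\begin{proof}
For the Hopf differential $f=(\psi_x-i\psi_y)^2$, equation \eqref{2.2} reads
\[
\bar\partial f=\partial(Q\chi)-\chi\,\partial Q.
\]
So in any disc compactly contained in $S$, $f$ is the sum of the Beurling transform of a bounded function, the Cauchy transform of a bounded function, and a holomorphic function. Hence $f$ and $|f|=|\nabla\psi|^2$ are locally in $BMO$, and $\psi\in W^{1,q}_{\rm loc}$ for all $q<\infty$.

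By approximation, \eqref{2.1} holds for bounded $\xi\in H^1$ with compact support. Taking for $\xi$ a test function divided by $\psi$ shows that $\psi$ is harmonic in $\set{\psi\ne0}$. The rest follows from $-\Delta\psi\ge0$ and the strong maximum principle.
\end{proof}

We will also use the following observation. If continuous superharmonic functions $\psi_j$ are bounded in $H^1_{\rm loc}$ and converge locally uniformly to $\psi$, then they converge strongly in $H^1_{\rm loc}$. To see this, test the locally bounded measures $-\Delta\psi_j$ against $\xi(\psi_j-\psi)$, where $\xi$ is a cutoff function.

For the rest of the section, $\psi$ is as in Theorem \ref{T1}. We denote by $M(Z,r)$ the mean of $|\nabla\psi|^2$ over the disc $B_r(Z)$.

\begin{lemma}\label{L7}
If $h<1$, then $\eta<h$ on $\R$.
\end{lemma}

\begin{proof}
Otherwise $\eta=h$ on a half-line $x>x_1$. There $\psi$ vanishes on $y=h$ and is harmonic on both sides, so it is smooth up to this line from either side. Equation \eqref{2.2} gives $(\psi_y^-)^2-(\psi_y^+)^2=a-b$. Since $\psi\ge\Psi_h$, with equality on the half-line, we have $0\le\psi_y^-\le\sqrt a$ and $\psi_y^+\ge\sqrt b$. Hence $\psi_y^-=\sqrt a$. By unique continuation, $\psi=\Psi_h$ in the connected set $\set{\psi<0}$. Then $\eta\equiv h$, contrary to assumption.
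\end{proof}

Next we show that both phases have positive density.

\begin{lemma}\label{L8}
For $Z$ in a compact subset of $F$ and small $r$, each of the sets $\set{\psi<0}$ and $\set{\psi\ge0}$ occupies an area of at least $\kappa r^2$ in $B_r(Z)$. If $u$ is even, then
\begin{equation}\label{5.1}
\eta(x)-\eta(0)\le C|x|\quad\text{for small }|x|.
\end{equation}
\end{lemma}

\begin{proof}
Where $\eta$ is a monotone function, each phase locally contains a quadrant with vertex $Z$. So we need only consider even $u$ and points $Z$ near the trough $Z_0=(0,\eta(0))$.

By Hopf's lemma in $\set{y<\eta(0)}$, we have $\psi(0,\eta(0)-r)\le-\kappa r$, while $\psi(0,\eta(0)+r)\ge0$. Thus $\psi$ oscillates by at least $\kappa r$ on $\partial B_r(Z_0)$, and $M(Z_0,r)\ge\kappa$ for small $r$.

Suppose that \eqref{5.1} fails. Then there are $x_j,r_j\searrow0$ with $x_j/r_j\to0$ and $r_j\le\eta(x_j)-\eta(0)$. Put
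\[
\psi_j(Y)=\frac{\psi(Z_0+r_jY)}{r_j\,M(Z_0,r_j/2)^{1/2}}.
\]
The functions $|\nabla\psi_j|^2$ have mean $1$ on $B_{1/2}$ and are bounded in $BMO(B_2)$ by Lemma \ref{L6}. By the John--Nirenberg inequality, a subsequence of $\psi_j$ converges uniformly on $\overline B_1$ to some $\psi_\infty\in C^{0,3/4}$ with $\psi_\infty(0)=0$. Equation \eqref{2.1} gives $\int_{B_{1/2}}|\nabla\psi_j|^2\le C\int_{B_1}\psi_j^2$, so $\psi_\infty\not\equiv0$.

In $B_1$, the function $\psi_j$ is negative and harmonic outside $\set{|Y_1|\le x_j/r_j,\ Y_2\ge0}$. So $\psi_\infty$ is harmonic and negative in $B_1$ slit along the nonnegative $Y_2$-axis. Comparison in a sector of opening $3\pi/2$ gives $\psi_\infty(0,-r)\le-\kappa r^{2/3}$ for small $r$. This contradicts $\psi_\infty\in C^{0,3/4}$ and proves \eqref{5.1}.

Now let $Z=(x_1,y_1)\in F$ be near $Z_0$, with $x_1\ge0$. The lower phase locally contains the lower right quadrant at $Z$. The upper phase locally contains $\set{|x|<x_1,\ y>y_1}$, which suffices when $r\le2(1+C)x_1$. It also locally contains the cone $\set{y>\eta(0)+C|x|}$. This suffices for larger $r$, since $|Z-Z_0|\le(1+C)x_1$.
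\end{proof}

\begin{lemma}\label{L9}
The function $\psi$ is locally Lipschitz in $S$.
\end{lemma}

\begin{proof}
Let $Z$ and $r$ be as in Lemma \ref{L8}, and write $M=M(Z,r)$. By Lemmas \ref{L6} and \ref{L8}, the mean of $|\nabla\psi|^2$ over each phase in $B_r(Z)$ is at least $M-C$. The positive and negative parts of $\psi$ are continuous and subharmonic and vanish at $Z$. So by the monotonicity formula of Alt, Caffarelli, and Friedman \cite{ACF},
\[
\frac1{r^4}\int_{B_r(Z)\cap\set{\psi>0}}|\nabla\psi|^2\int_{B_r(Z)\cap\set{\psi<0}}|\nabla\psi|^2
\]
is nondecreasing in $r$, and hence bounded. Since $\nabla\psi=0$ a.e.\ on $\set{\psi=0}$, it follows that $M\le C$. If $X$ is at a small distance $r$ from $F$ and $Z\in F$ is a nearest point, then $\psi$ is harmonic in $B_r(X)$, and so $|\nabla\psi(X)|^2\le4M(Z,2r)\le C$.
\end{proof}

By Lemma \ref{L7}, $F\subset\set{y<h}$, and this is trivially true when $h=1$. So $Q$ is positive and analytic near each point of $F$.

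\begin{lemma}\label{L10}
Let $Z\in F$. Along some sequence $r\to0$,
\[
\frac{\psi(Z+rY)}r\to\beta\,(Y\cdot\nu)_+-\alpha\,(Y\cdot\nu)_-,\qquad \chi(Z+rY)\to\chi_{\set{Y\cdot\nu<0}},
\]
locally uniformly and in $L^1_{\rm loc}$, respectively. Here $|\nu|=1$, $\alpha>0$, $\beta\ge0$, and $\alpha^2-\beta^2=Q(Z)$.
\end{lemma}

\begin{proof}
Take $Z$ as the origin. Following Weiss \cite{We}, put
\[
W(r)=\frac1{r^2}\int_{B_r}\big(|\nabla\psi|^2+Q\chi\big)-\frac1{r^3}\int_{\partial B_r}\psi^2.
\]
Radial cutoffs in \eqref{2.1} and radial vector fields in \eqref{2.2} give, for a.e.\ $r$,
\[
W'(r)=\frac2{r^2}\int_{\partial B_r}\Big(\partial_r\psi-\frac\psi r\Big)^2+\frac1{r^3}\int_{B_r}\chi\,X\cdot\nabla Q.
\]
The last term is bounded, and $W$ is bounded by Lemma \ref{L9}. So the first term is integrable near $r=0$, and every blow-up limit $\psi_\infty$ is homogeneous of degree one. It is harmonic where it is nonzero, so each component of $\set{\psi_\infty\ne0}$ is a half-plane. Thus $\psi_\infty$ is linear on each side of some line through the origin.

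Since $\eta$ is piecewise monotone, $F\cap B_r$ has length at most $Cr$. So the rescalings of $\chi$ converge in $L^1_{\rm loc}$, along a subsequence, to a characteristic function $\chi_\infty$. It is nonconstant by Lemma \ref{L8}. The rescalings of $\psi$ converge strongly in $H^1_{\rm loc}$, so $(\psi_\infty,\chi_\infty)$ satisfies \eqref{2.2} with $Q$ replaced by the constant $Q(Z)>0$. Hence $\chi_\infty$ is constant on each side of the line, and $|\nabla\psi_\infty|^2-Q(Z)\chi_\infty$ has the same value on the two sides. Finally, $\psi_\infty\le0$ where $\chi_\infty=1$, and $\psi_\infty\ge0$ where $\chi_\infty=0$.
\end{proof}

The passage from flatness to smoothness rests on two results of De Silva, Ferrari, and Salsa.

\begin{lemma}[{\cite[Theorem 1.1]{DFS1} and \cite{DFS2}}]\label{L11}
Let $w$ be a Lipschitz viscosity solution in $B_1$ of
\[
\Delta w=f\ \text{ in }\set{w>0}\cup\set{w\le0}^\circ,\qquad (w_\nu^+)^2-(w_\nu^-)^2=1\ \text{ on }\partial\set{w>0},
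\]
where $f$ is bounded and is continuous in each phase. There is a $\delta>0$, depending only on bounds for $f$ and $\nabla w$, with the following property. If $w\le0$ in $\set{y\le-\delta}$ and $w>0$ in $\set{y>\delta}$, then $\partial\set{w>0}$ is of class $C^{1,\gamma}$ in $B_{1/2}$ for some $\gamma>0$. If, in addition, $f$ agrees in each phase with a H\"older continuous function, then $\partial\set{w>0}$ is of class $C^{2,\gamma'}$ there for some $\gamma'>0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T1}]
Near $F$, put $w=-\psi/\sqrt Q$. By Lemmas \ref{L6} and \ref{L9}, $w$ is locally Lipschitz, and in each phase $\Delta w$ is continuous and locally bounded up to $F$. By Lemma \ref{L10}, $w$ has at each $Z\in F$ a blow-up limit $\alpha(Y\cdot e)_+-\beta(Y\cdot e)_-$ with $\alpha>0$, $\beta\ge0$, and $\alpha^2-\beta^2=1$.

Suppose that a comparison function with slopes $\alpha'>0$ and $\beta'\ge0$ touches $w$ from below at $Z$. Blowing up shows that its normal is $e$, that $\alpha'\le\alpha$, and that $\beta'\ge\beta$. Hence $\alpha'^2-\beta'^2\le1$. Touching from above gives the reverse inequalities, so $w$ is a viscosity solution. The convergence of $\chi$ in Lemma \ref{L10}, together with Lemma \ref{L8}, gives the flatness required in Lemma \ref{L11} at a small scale around $Z$. Therefore $F$ is of class $C^{1,\gamma}$.

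By Schauder theory, $\nabla\psi$ is H\"older continuous up to $F$ from either side. The free boundary condition then holds pointwise by Lemma \ref{L10}, and $F$ is of class $C^{2,\gamma'}$ by Lemma \ref{L11}. By Lemma \ref{L6}, on the upper side of $F$ either $\psi\equiv0$, or $\psi>0$ and then $\nabla\psi^+\ne0$ by Hopf's lemma. If $h<1$, the second case holds, since $\psi\ge\Psi_h>0$ for $y>h$. The hodograph theorems of \cite{KN} and \cite{KNS}, for one and two nondegenerate phases respectively, show that a $C^2$ free boundary with such analytic data is analytic. So $F$ is an analytic curve, and $\psi$ is smooth up to it from either side.

It remains to exclude a vertical tangent at a point $Z\in F$. By \eqref{5.1} there is none at the trough. So we may assume that $\psi$ is nonincreasing in $x$ near $Z$, with the upper fluid on the left and the lower fluid on the right. The function $v=\psi/(h-y)$ satisfies $v_x\le0$ and $v_y\ge0$ on both sides of $F$, and $v_y^\pm(Z)=0$. Consequently
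\[
v_{xy}^-(Z)\ge0,\qquad v_{xy}^+(Z)\le0.
\]
On $F$ we have
\[
|\nabla v^-|^2-|\nabla v^+|^2=\frac{a-b}{(h-y)^2}+\frac{2\lambda}{h-y}.
\]
Differentiating along $F$ at $Z$ in the upward direction gives
\[
0\ge2v_x^-v_{xy}^--2v_x^+v_{xy}^+=\frac{2(a-b)}{(h-y)^3}+\frac{2\lambda}{(h-y)^2}>0,
\]
which is absurd. Hence $\eta$ has no jumps, and it is analytic on $\set{\eta<1}$.
\end{proof}

\section{Solitary waves}\label{Solitary}

This section is devoted to Theorem \ref{T2}. Necessity comes from the conservation of flow force, a classical argument (cf.\ \cite{AT1}) that we include for completeness.

\begin{lemma}\label{L12}
Let $\psi=\Psi_h+u$ be an even classical solution whose interface $\eta\le h$ is nonconstant. If $\norm{u'}^2$ and $V(u)$ are integrable on $\R$, then $P(\eta(0))<0$.
\end{lemma}

\begin{proof}
We have $\partial_x(\psi_y^2-\psi_x^2)=2\,\partial_y(\psi_x\psi_y)$ in each layer, $\psi_x=0$ on the walls, and $\psi_x^\pm=-\eta'\psi_y^\pm$ on $F$. Hence
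\[
\frac d{dx}\Big(V(u(x))-\norm{u'(x)}^2\Big)=\eta'\Big(Q-|\nabla\psi^-|^2+|\nabla\psi^+|^2\Big)=0.
\]
The constant $V(u)-\norm{u'}^2$ is integrable, so it is zero. Since $u'(0)=0$, Lemma \ref{L1} gives $P(\eta(0))+d^2=0$. If $d=0$, then $\psi$ and $\Psi_{\eta(0)}$ have the same Cauchy data on $x=0$. In that case $\psi$ is an affine function of $y$ in the lower layer, and $\eta$ is constant. So $d>0$.
\end{proof}

For a classical solution with $\eta\le h$, Lemma \ref{L1} can be rewritten as
\begin{equation}\label{6.1}
V(u(x))=\int_0^{\eta}\big(\psi_y-\sqrt a\big)^2dy+\int_{\eta}^1\big(\psi_y-\sqrt b\big)^2dy-\lambda(h-\eta)^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that there is a solitary wave of depression. By \eqref{6.1}, Lemma \ref{L12} applies to it, and so
\[
\lambda_*\le p(\eta(0))<\lambda<p(h).
\]
Since $\eta(0)<h$ and $p$ decreases on $(0,h_*]$, we also get $h>h_*$.

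Conversely, assume \eqref{2.3}, and let $u$ be a minimizer of $J$ on $\M$. By Proposition \ref{P2}, such a $u$ exists and $\psi=\Psi_h+u$ is a variational solution. It is continuous in $S$ by Lemma \ref{L6}, and at the walls because $0\le u(x)\le u(0)\in H^1_0(0,1)$. Since $u(0)\in\N$, Lemma \ref{L1} shows that $\eta(0)<h$. By Theorem \ref{T1}, $\psi$ is a classical solution with analytic interface $\eta<h$.

As $x\to\infty$, we have $u(x)\to0$ in $E$, and $V(u(x))$ is bounded along a sequence. By monotonicity, $u(x)\to0$ uniformly. Hence $\sqrt a\,(h-\eta(x))=u(x,\eta(x))\to0$. For large $|x|$ we then have $V(u(x))\ge P(\eta(x))\ge\kappa(h-\eta(x))^2$, so $h-\eta\in L^2(\R)$. The energy is finite by \eqref{6.1} and $J(u)<\infty$. Finally, $\eta$ is analytic, nonconstant, and nondecreasing on $[0,\infty)$, and so it is strictly increasing there.
\end{proof}

\section{Limiting cases}\label{Limits}

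We conclude with the proofs of Theorems \ref{T3} and \ref{T4}. For $\lambda=\lambda_*$,
\begin{equation}\label{7.1}
P(\eta)=\lambda_*\frac{(h-\eta)^2(\eta-h_*)^2}{\eta(1-\eta)},\qquad 0<\eta\le h.
\end{equation}
When $h=1$ we put $P(1)=0$, and Lemma \ref{L1} remains valid.

\begin{lemma}\label{L13}
Fix $a\ge b>0$, and let $\lambda_j\to\lambda_*$ and $h_j\to h\in(h_*,1]$, with $h_j<1$. Let $\psi_j=\Psi_{h_j}+u_j$ be classical and variational solutions for these parameters, where each $u_j$ is a horizontal translate of a monotone function. Assume that
\[
L_{u_j}\ge0\ \text{a.e.},\qquad\int_\R L_{u_j}\,dx\le C_0,\qquad\psi_j\le\Psi_{h_*}+o(1)\ \text{uniformly}.
\]
Then a subsequence converges locally uniformly in $S$ to a variational solution $\psi=\Psi_h+u\in C(\overline S)$ for $(h,\lambda_*)$, and $\eta_j\to\eta$ a.e. The function $u$ is a translate of a monotone function, $\psi\le\Psi_{h_*}$, and
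\begin{equation}\label{7.2}
\int_\R\Big(\norm{u'(x)}^2+P(\eta(x))+\big\|\partial_y(\psi(x,\cdt)-\Psi_{\eta(x)})\big\|^2\Big)dx\le C_0.
\end{equation}
\end{lemma}

\begin{proof}
The $\psi_j$ are bounded in $H^1$ on bounded subsets of $S$. By Lemma \ref{L6} and the observation following it, a subsequence converges locally uniformly and strongly in $H^1_{\rm loc}(S)$. The limit satisfies $\Psi_h\le\psi\le\Psi_{h_*}$, so it is continuous at the walls. If the centers of symmetry of the $u_j$ stay bounded, $u$ is a translate of an even monotone function. In our applications they otherwise tend to $-\infty$, or each $u_j$ is nonincreasing in $x$, and then $u$ is nonincreasing in $x$. (If they tend to $+\infty$, the same holds after a reflection.)

By Helly's theorem we may assume that $\eta_j\to\tilde\eta$ a.e., where $\tilde\eta\ge h_*$ is piecewise monotone. In the interior of $\set{y<\tilde\eta}$, which is connected, $\psi$ is harmonic and nonpositive, and it is negative near the bottom. So it is negative throughout this set. Since $\psi\ge0$ in $\set{y>\tilde\eta}$, we get $\tilde\eta=\eta$ a.e.\ and $\chi_{\set{\psi_j<0}}\to\chi_{\set{\psi<0}}$ in $L^1_{\rm loc}$. Hence the conditions of Definition \ref{D1} pass to the limit. Finally, $\int_{-r}^rL_{u_j}\,dx\le C_0$ for each $r$, and lower semicontinuity and Lemma \ref{L1} give \eqref{7.2}.
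\end{proof}

Suppose that the limit $u$ is nonincreasing in $x$ and that $h_*<\eta(0)<h$. Then \eqref{7.1} and \eqref{7.2} force $\eta(-\infty)=h_*$ and $\eta(\infty)=h$. The last term in \eqref{7.2} tends to zero along sequences $x\to\pm\infty$. By monotonicity,
\begin{equation}\label{7.3}
\psi(x,\cdot)\to\Psi_{\eta(\pm\infty)}\quad\text{uniformly as }x\to\pm\infty.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
Denote the waves by $\psi_j$ and the corresponding functions $P$ by $P_j$. By Lemma \ref{L12}, $p(\eta_j(0))<\lambda_j$. So $\eta_j(0)\to h_*$, and $T_j$ is defined for large $j$. Since the profile at $x=0$ lies in $\N$ and $\min P_j\to0$, Lemma \ref{L1} shows that $\psi_j(0,\cdot)\to\Psi_{h_*}$ in $H^1(0,1)$. By this, monotonicity, and Proposition \ref{P2}, Lemma \ref{L13} applies to any horizontal translates of the $\psi_j$.

Suppose that $T_j$ is bounded along a subsequence, and apply the lemma without translating. The limit is even, with $\eta(0)=h_*$ and $\eta\ge(h+h_*)/2$ for large $|x|$. It is a classical solution by Theorem \ref{T1}. By \eqref{7.2} and Lemma \ref{L12}, $P(\eta(0))<0$, which contradicts \eqref{7.1}. So $T_j\to\infty$.

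Now apply the lemma to $\psi_j(T_j+x,y)$. The limit is nonincreasing in $x$, with $\eta\le(h+h_*)/2$ for $x<0$ and $\eta\ge(h+h_*)/2$ for $x>0$. By Theorem \ref{T1} it is a classical solution with analytic interface, so $\eta(0)=(h+h_*)/2$. By \eqref{7.3} it is a bore, and $\eta$ is strictly increasing by analyticity. The interfaces converge locally uniformly because they are monotone on each bounded interval for large $j$, and their limit is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $h_j\nearrow1$. The bores just constructed satisfy the hypotheses of Lemma \ref{L13}, with $\eta_j(0)=(h_j+h_*)/2$. Let $\psi$ be the resulting limit, for which $h=1$. Since $\psi\le\Psi_{h_*}$ and $\Psi_{h_*}$ now vanishes on $[h_*,1]$, we have $\psi=0$ above the interface. By Theorem \ref{T1}, $\eta$ is continuous, it is analytic where $\eta<1$, and \eqref{1.1} holds classically. In particular $\eta(0)=(1+h_*)/2$, and \eqref{7.3} gives $\eta(-\infty)=h_*$ and $(iii)$.

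Suppose that $\eta<1$ on all of $\R$. Extend $\psi$ by zero to $y\ge1$. Then, in $\set{y>0}$,
\[
-\Delta\psi=\sqrt Q\;{\cal H}^1|_F,
\]
where ${\cal H}^1$ is arc length. Translate this identity by $t$ in $x$ and let $t\to\infty$. By \eqref{7.3}, the left-hand side tends to $\sqrt a\,dx$ on the line $y=1$. Since $\eta$ increases to $1$, we have $\int_t^\infty|\eta'|\,dx\to0$, so the right-hand side tends to $\sqrt{a-b}\,dx$ on that line. This is impossible, as $b>0$. So $\eta$ reaches $1$, and after a translation $(i)$ holds.

It remains to bound $\nabla\psi$ near $Z=(0,1)$. Since $\Psi_1\le\psi\le0$, we have $|\nabla\psi|\le\sqrt a$ on the part of the lid where $x>0$, and $|\nabla\psi|=\sqrt Q$ on $F$. So for large $K$, the function $(|\nabla\psi|-K)_+$, extended by zero outside the lower fluid, is subharmonic in a punctured disc about $Z$. The extended function $-\psi$ is subharmonic and at most $\sqrt a\,r$ in $B_r(Z)$. By Caccioppoli's inequality, the means of $|\nabla\psi|^2$ over $B_r(Z)$ are bounded. The mean value inequality in the discs $B_{|X-Z|/2}(X)$ now bounds $|\nabla\psi(X)|$, and $(ii)$ follows.
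\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AM} F. Alessio and P. Montecchiari. Brake orbits type solutions to some class of semilinear elliptic equations. {\em Calc. Var. Partial Differential Equations}, 30:51--83, 2007.

\bibitem{ACF} H.~W. Alt, L.~A. Caffarelli, and A. Friedman. Variational problems with two phases and their free boundaries. {\em Trans. Amer. Math. Soc.}, 282:431--461, 1984.

\bibitem{AT1} C.~J. Amick and R.~E.~L. Turner. A global theory of internal solitary waves in two-fluid systems. {\em Trans. Amer. Math. Soc.}, 298:431--484, 1986.

\bibitem{AT2} C.~J. Amick and R.~E.~L. Turner. Small internal waves in two-fluid systems. {\em Arch. Rational Mech. Anal.}, 108:111--139, 1989.

\bibitem{Be} T.~B. Benjamin. Gravity currents and related phenomena. {\em J. Fluid Mech.}, 31:209--248, 1968.

\bibitem{Bu} G.~R. Burton. Uniqueness for the circular vortex-pair in a uniform flow. {\em Proc. Roy. Soc. London Ser. A}, 452:2343--2350, 1996.

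\bibitem{CWW1} R.~M. Chen, S. Walsh, and M.~H. Wheeler. Global bifurcation for monotone fronts of elliptic equations. arXiv preprint, 2020.

\bibitem{CWW2} R.~M. Chen, S. Walsh, and M.~H. Wheeler. Extreme internal waves: gravity currents and overturning fronts. arXiv preprint, 2025.

\bibitem{DFS1} D. De Silva, F. Ferrari, and S. Salsa. Two-phase problems with distributed sources: regularity of the free boundary. {\em Anal. PDE}, 7:267--310, 2014.

\bibitem{DFS2} D. De Silva, F. Ferrari, and S. Salsa. Regularity of higher order in two-phase free boundary problems. {\em Trans. Amer. Math. Soc.}, 371:3691--3720, 2019.

\bibitem{DV} F. Dias and J.-M. Vanden-Broeck. On internal fronts. {\em J. Fluid Mech.}, 479:145--154, 2003.

\bibitem{JT} L. Jeanjean and K. Tanaka. A note on a mountain pass characterization of least energy solutions. {\em Adv. Nonlinear Stud.}, 3:445--455, 2003.

\bibitem{JP} D. Jerison and K. Perera. Higher critical points in an elliptic free boundary problem. {\em J. Geom. Anal.}, 28:1258--1294, 2018.

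\bibitem{KN} D. Kinderlehrer and L. Nirenberg. Regularity in free boundary problems. {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 4:373--391, 1977.

\bibitem{KNS} D. Kinderlehrer, L. Nirenberg, and J. Spruck. Regularity in elliptic free boundary problems I. {\em J. Analyse Math.}, 34:86--119, 1978.

\bibitem{KW} D. Kriventsov and G.~S. Weiss. A min-max variational approach to the existence of gravity water waves. arXiv preprint, 2025.

\bibitem{Mi} A. Mielke. Homoclinic and heteroclinic solutions in two-phase flow. In {\em Structure and Dynamics of Nonlinear Waves in Fluids}. World Scientific, 1995.

\bibitem{Ni} W.-M. Ni. On the existence of global vortex rings. {\em J. Analyse Math.}, 37:208--247, 1980.

\bibitem{Pe} K. Perera. On nonminimizing solutions of elliptic free boundary problems. arXiv preprint, 2020.

\bibitem{TV} R.~E.~L. Turner and J.-M. Vanden-Broeck. Broadening of interfacial solitary waves. {\em Phys. Fluids}, 31:2486--2490, 1988.

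\bibitem{We} G.~S. Weiss. Partial regularity for weak solutions of an elliptic free boundary problem. {\em Comm. Partial Differential Equations}, 23:439--455, 1998.

\end{thebibliography}

\end{document}
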